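# Subexponential-Time Approximation for Triangulation of Minimum Treewidth

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that treewidth can be approximated within a constant factor in time subexponential in the treewidth. For every fixed $\epsilon>0$, one randomized algorithm achieves the factor $2+\epsilon$ in time $2^{o(k)}n^{O(1)}$, and a second achieves the factor $3+\epsilon$ in time $2^{o(k)}n\lg^{O(1)}n$. Earlier constant-factor algorithms take time exponential in $k$. Our main tool is a sparsification theorem for vertex cuts. It reduces the search for a nearly minimum separator of $k$ terminals, in a graph of any size, to $2^{\delta k}$ instances with $O_\delta(k)$ vertices each, for any $\delta>0$. These instances are then solved by the recent subexponential algorithm for 3-SAT, which we use as a black box.

## 1 INTRODUCTION

A graph $G$ has treewidth at most $k-1$ when edges can be added to it so that it becomes chordal and has no clique of more than $k$ vertices. Finding such a *triangulation* is the first step of junction-tree inference and of most dynamic programming on graphs of small treewidth. A factor-$\alpha$ approximation algorithm is given $G$ and $k$. It either finds a triangulation of clique number at most $\alpha k$, up to an additive constant, or reports that the treewidth exceeds $k-1$. The basic question is how much time a constant $\alpha$ requires.

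This paper shows that exponential dependence on $k$ is unnecessary. We give two randomized algorithms for $n$-vertex graphs and any fixed $\epsilon>0$. The first has factor $2+\epsilon$ and takes time $2^{o(k)}n^{O(1)}$ (Theorem 4.3). The second has factor $3+\epsilon$ and takes time $2^{o(k)}n\lg^{O(1)}n$ (Theorem 4.7).

Earlier algorithms fall into two groups, both represented in [Amir, 2001]. Those in the first group run in polynomial time. Amir obtained the factor $O(\lg k)$, and [Feige et al., 2008] improved it to $O(\sqrt{\lg k})$. Amir also recorded the question of whether a constant factor is possible in polynomial time. This was ruled out under the small-set expansion hypothesis [Wu et al., 2014], and recently under $\mathrm P\ne\mathrm{NP}$ [Bonnet, 2026].

Algorithms in the second group achieve a constant factor in time exponential in $k$ [Robertson and Seymour, 1995, Becker and Geiger, 1996]. Amir's fastest has factor $4\frac12$ and takes time $O(2^{3k}n^2k^{3/2})$. Time $2^{O(k)}n$ suffices for factor 5 [Bodlaender et al., 2016] and for factor 2 [Korhonen, 2021], and the base for factor 2 has been lowered to 81 [Belbasi et al., 2024]. Factor $1+\epsilon$ is possible in time $k^{O(k/\epsilon)}n^4$ [Korhonen and Lokshtanov, 2023]. Korhonen asked for a constant factor in time $c^kn$ with a small base $c$. Up to logarithmic factors in $n$, our second algorithm achieves every $c>1$. For edge separators, [Manurangsi and Trevisan, 2018] obtain factor $O(r)$ in time $\exp(n/2^{r^2})n^{O(1)}$. There the factor grows as the base approaches 1, and the exponent depends on $n$.

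Our time bounds use the $2^{o(N)}$ algorithm for 3-SAT on $N$ variables from the recent preprints that refute the Exponential Time Hypothesis [Claude, 2026, OpenAI, 2026]. See [Kundu et al., 2026] for a study of the parameterized consequences. That algorithm does not apply to treewidth directly. A separator consists of $k$ vertices out of $n$, so the natural formula has $\Theta(n)$ variables. The cut-covering theorem of [Kratsch and Wahlström, 2020] reduces the number of candidate vertices to a polynomial in $k$, but we need $O(k)$.

Our main contribution closes this gap (Theorem 3.8). Given $w$ terminals and $\delta>0$, we sample a set of $O_\delta(w)$ vertices in polynomial time. For any partition of the terminals into a fixed number of parts, the set contains a cut within $\delta w$ of the minimum with probability at least $2^{-\delta w}$. This is a counterpart for vertex cuts of the sparsification lemma of [Impagliazzo et al., 2001]. It does not depend on any result about 3-SAT.

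Section 2 gives definitions and two known lemmas. Section 3 proves the sparsification theorem, and Section 4 derives the two algorithms.

## 2 TREEWIDTH

Throughout, $G=(V,E)$ is an undirected graph with $n$ vertices. For $R\subseteq V$, let $N(R)$ be the set of vertices outside $R$ with a neighbor in $R$, and let $N[R]=R\cup N(R)$. Parts of a partition may be empty.

**Definition 2.1** *A* tree decomposition *of $G$ is a tree whose nodes carry subsets of $V$, called* bags. *Every edge lies in some bag, and the bags containing any given vertex form a nonempty subtree. The* width *is the largest bag size minus one. The* treewidth *of $G$ is the least width of a tree decomposition of $G$.*

Turning each bag into a clique gives a triangulation whose clique number is the largest bag size. We therefore construct tree decompositions.

**Definition 2.2** *A* $t$-way separation *of $G$ is a partition $(S_1,\dots,S_t,X)$ of $V$ with no edge between distinct sets $S_i$. The set $X$ is its* separator. *It* respects *a partition $\pi=(W_1,\dots,W_t)$ of a set $W\subseteq V$ if $W\cap S_i\subseteq W_i$ for all $i$. In that case $X$ is a* $\pi$-cut. *The least size of a $\pi$-cut is $\mu(\pi)$.*

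A $\pi$-cut may contain vertices of $W$, so $\mu(\pi)\le|W|$. A partition of $W$ into three parts is *balanced* if each part has at most $|W|/2$ vertices.

**Lemma 2.3 ([Robertson and Seymour, 1986, Becker and Geiger, 1996])** *If $G$ has treewidth at most $k-1$ and $W\subseteq V$, then $G$ has a 3-way separation with $|X|\le k$ and $|W\cap S_i|\le|W|/2$ for all $i$.*

If $|W|\ge2$, then $3\lfloor|W|/2\rfloor\ge|W|$. We can then distribute $W\cap X$ among the sets $W\cap S_i$ to obtain a balanced partition $\pi$ with $\mu(\pi)\le k$.

The *torso* of $G$ on $Z\subseteq V$ has vertex set $Z$. Two vertices are adjacent in it if $G$ has a path between them with no inner vertex in $Z$. A separation of $G$ with $X\subseteq Z$ restricts to a separation of the torso. Conversely, a separation of the torso extends to $G$ with the same separator, because the neighborhood of each component of $G-Z$ is a clique of the torso.

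The next lemma generalizes the local improvement step of [Korhonen, 2021].

**Lemma 2.4 ([Korhonen and Lokshtanov, 2023])** *Suppose we are given a tree decomposition of $G$, a largest bag $W$, a set $Z\supseteq W$, and a tree decomposition of the torso on $Z$ whose bags have fewer than $|W|$ vertices. In polynomial time we can find a tree decomposition of $G$ with no bag larger than $|W|$ and with strictly fewer bags of size $|W|$.*

## 3 SPARSIFYING MULTIWAY VERTEX CUTS

Fix $t\ge2$, a rational $\delta\in(0,1)$, and a set $W\subseteq V$ of size $w\ge1$. For the analysis, also fix a partition $\pi$ of $W$ into $t$ parts. The algorithm does not know $\pi$.

The algorithm grows one region on each side of an unknown cut. It repeatedly draws a connected set that is well linked to the rest of the graph, and guesses its side. We show that a guess is either almost free or makes a lot of progress. When no such set can be drawn from a well-spread distribution, the remaining graph is covered by sets with bounded neighborhoods, and only $O(w)$ of these matter.

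Choose the following constants, in order. They depend only on $t$ and $\delta$.

- A rational $\sigma\in(0,1)$ such that $\beta=(1-\sigma)^2$ satisfies $\beta^{3t}\ge2^{-\delta/2}$.
- An integer $M\ge1$ with $\beta^M\le\sigma(1-\sigma)/t$.
- $\eta=\delta/4$ and $r=\lceil5M+6M/\eta\rceil$.

In this section, polynomial time means $c\cdot n^{O(1)}$, where $c$ depends on $t,\delta$ and the exponent does not.

### 3.1 GROWING REGIONS

A *state* is a tuple $(A_1,\dots,A_t)$ of subsets of $V\setminus W$, called *regions*, with $A_i\cap N[A_j]=\emptyset$ for $i\ne j$. For a state, put

$$T=W\cup\bigcup_iN(A_i),\qquad F=V\setminus\Big(T\cup\bigcup_iA_i\Big),\qquad \Phi=\sum_i|N(A_i)|.$$

Note that $N(F)\subseteq T$. Let $D$ be the set of vertices that lie in at least two of the sets $N(A_i)$.

An *$i$-extension* is a set $R\supseteq A_i$ that avoids $W$ and every $N[A_j]$ with $j\ne i$. Replacing $A_i$ by $R$ gives a state. No extension meets $D$.

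Regions will only grow. Hence $D$ only grows, and every $i$-extension in a later state is an $i$-extension in every earlier state.

For $Y\subseteq F$, the *price* of putting $Y$ on side $i$ is

$$m_i(Y)=\min\{|N(R)|: R\text{ is an }i\text{-extension},\ Y\subseteq R\}-|N(A_i)|.$$

The operation *grow*$(i,Y)$ replaces $A_i$ by an inclusion-maximal set attaining this minimum. It takes polynomial time by minimum vertex cut computations.

A state is *closed* if, for every $i$, each $i$-extension $R\ne A_i$ has $|N(R)|>|N(A_i)|$. We *close* a state by applying grow$(i,\emptyset)$ for $i=1,\dots,t$. One pass suffices, since growing one region only removes extensions of the others.

In a closed state, $m_i(Y)\ge1$ for every nonempty $Y\subseteq F$. If a later state has $Y$ inside its $i$th region, then its potential $\Phi'$ satisfies

$$\Phi'\ge\Phi+m_i(Y).\tag{1}$$

A separation $(S_1,\dots,S_t,X)$ *fits* a state if it respects $\pi$ and $A_i\subseteq S_i$ for all $i$. This forces $D\subseteq X$. The state is *good* if some fitting separation has

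$$|X|\le\mu(\pi)+\eta|D|.$$

We call such a separation a *witness*. The following is a form of the pushing argument of [Marx, 2006, Chen et al., 2009].

**Lemma 3.1** *Let $(S_1,\dots,S_t,X)$ fit a state, and let $R$ be an $i$-extension. Then $R\cap S_i$ is an $i$-extension. After $A_i$ is replaced by $R$, some fitting separation has a separator of size at most $|X|+|N(R)|-|N(R\cap S_i)|$.*

PROOF The first claim holds because $A_i\subseteq R\cap S_i\subseteq R$. Let $O=N(R)\setminus(S_i\cup X)$, and put

$$S_i'=S_i\cup R,\qquad S_j'=S_j\setminus N[R]\ \ (j\ne i),\qquad X'=(X\setminus R)\cup O.$$

This is a separation. It fits the new state, because $R$ avoids $W$ and $N[R]$ avoids $A_j$ for $j\ne i$.

Every vertex of $N(R\cap S_i)$ lies in $X\cap R$ or in $N(R)\setminus O$. Therefore

$$|X'|-|X|=|O|-|X\cap R|\le|N(R)|-|N(R\cap S_i)|.\qquad∎$$

**Corollary 3.2** *Let a state be good, with witness $(S_1,\dots,S_t,X)$.*

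1. *$|X|\le2w$ and $|X|\le\mu(\pi)+\delta w/2$.*
2. *If $Y\subseteq F\cap S_i$, then grow$(i,Y)$ yields a good state. In particular, closing preserves goodness.*
3. *If the state is closed, then $\Phi\le3tw$.*

PROOF Since $D\subseteq X$, we have $(1-\eta)|X|\le\mu(\pi)\le w$. Thus $|D|\le|X|\le2w$, which gives the first claim.

For the second, let $R$ be the set chosen by grow$(i,Y)$. The extension $R\cap S_i$ also contains $Y$, so $|N(R)|\le|N(R\cap S_i)|$. Apply Lemma 3.1.

For the third, $S_i\setminus W$ is an $i$-extension whose neighborhood lies in $X\cup W$. Hence $|N(A_i)|\le3w$. ∎

### 3.2 THICK AND THIN SETS

A set $Y\subseteq F$ is *thin* if there is a set $P$ with $Y\subseteq P\subseteq F$ and $|N(P)\setminus D|<r$. We call $P$ an *envelope* of $Y$. Otherwise $Y$ is *thick*. Subsets of thin sets are thin.

By Menger's theorem, $Y$ is thick exactly when there are $r$ paths from $Y$ to $T\setminus D$ that have their inner vertices in $F\setminus Y$ and are disjoint outside $Y$. The first vertices of these paths also form a thick set. One flow computation therefore finds either an envelope of $Y$ or a thick subset of at most $r$ vertices.

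Guessing the side of a thick set is wasteful if two sides have a low price. In that case we can make progress without guessing.

**Lemma 3.3** *In a closed state, let $Y$ be thick, with $m_i(Y)\le M$ and $m_j(Y)\le M$ for some $i\ne j$. Let $R_i,R_j$ be extensions attaining these prices. Replacing $A_i$ by $R_i$ and $A_j$ by $R_j'=R_j\setminus N[R_i]$ gives a state. If the old state is good, so is the new one.*

PROOF The set $R_j'$ contains $A_j$ and avoids $N[R_i]$. It is thus a $j$-extension both before and after the replacement of $A_i$, and the result is a state. Write $a_j=|N(A_j)|$ and

$$U_i=N(R_i)\cap R_j,\qquad U_j=N(R_j)\cap R_i,\qquad U=N(R_i)\cap N(R_j).$$

A neighbor of $R_j'$ cannot lie in $R_i$. So $N(R_j')$ is contained in $\Sigma=(N(R_j)\setminus U_j)\cup U_i$. Since the old state is closed,

$$a_j\le|N(R_j')|\le|\Sigma|\le a_j+M-|U_j|+|U_i|.$$

Hence $|U_j|\le|U_i|+M$. By symmetry $|U_i|\le|U_j|+M$, and so

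$$a_j\le|N(R_j')|\le|\Sigma|\le a_j+2M.\tag{2}$$

Start from a witness and apply Lemma 3.1 first to $R_i$ and then to $R_j'$. Both intersections in that lemma are extensions in the old closed state. The separator therefore grows by at most $M$ in the first application and, by (2), at most $2M$ in the second. It remains to show that $D$ gains at least $3M/\eta$ vertices.

The set $P=R_i\cap R_j$ satisfies $Y\subseteq P\subseteq F$ and $N(P)\subseteq U_i\cup U_j\cup U$. Since $Y$ is thick,

$$r\le|U_i|+|U_j|+|U\setminus D|\le2\big(|U_i|+|U\setminus D|\big)+M.$$

The sets $U_i$ and $U\setminus D$ are disjoint, avoid $D$, and lie in $\Sigma\cap N(R_i)$. By (2), all but at most $2M$ of their vertices also lie in $N(R_j')$, and so enter $D$. The gain is at least $(r-M)/2-2M\ge3M/\eta$. ∎

We want a connected thick set that is likely to miss the unknown separator. The next lemma uses the multiplicative-weights method for fractional packing [Plotkin et al., 1995].

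**Lemma 3.4** *For any state, we can find one of the following in polynomial time.*

- *A* packing: *a nonempty list of connected thick subsets of $F$, with repetitions allowed, such that each vertex lies in at most a fraction $\sigma/(2w)$ of them.*
- *A* cover: *a set $B\subseteq F$ and a family $\mathcal B$ of thin sets, with $|B|,|\mathcal B|\le24rw/\sigma$, such that every component of $G[F\setminus B]$ is thin or lies in $\bigcup\mathcal B$.*

PROOF If $F=\emptyset$, return the empty cover. Otherwise let $p=\sigma/(6w)$, $\rho=p/r$ and $q=\lceil\lg(2n)/p\rceil$. Start with weights $y_v=1$ on $F$ and perform up to $q$ rounds.

In a round, let $x_v=y_v/y(F)$. The *ball* of $v\in F$ consists of the vertices reachable from $v$ by a path in $G[F]$ of $x$-weight at most $\rho$, counting both ends. Suppose some ball is thick. Choose a thick subset of it with at most $r$ vertices, and let $Y$ be the union of the corresponding paths from $v$. Then $Y$ is connected and thick, and $x(Y)\le p$. Append $Y$ to the list and double $y$ on $Y$.

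Each round multiplies $y(F)$ by at most $1+p$. If all $q$ rounds are completed, a vertex that lies in $d$ listed sets satisfies $2^d\le n(1+p)^q$. So $d\le\lg n+2pq\le3pq$, and the list is a packing.

Otherwise, in some round every ball is thin. Let $B=\{v:x_v>\rho/4\}$. From $F\setminus B$, greedily remove disjoint connected sets of weight in $(\rho/4,\rho/2]$. This is possible while some remaining component has weight greater than $\rho/4$. For each removed set, put the ball of one of its vertices into $\mathcal B$. Both $|B|$ and $|\mathcal B|$ are at most $4/\rho=24rw/\sigma$.

Consider a component of $G[F\setminus B]$. If nothing was removed from it, then its weight is at most $\rho/4$, so it lies in a ball and is thin. Otherwise each of its remaining pieces has weight at most $\rho/4$ and is adjacent to a removed set. That piece and the removed set both lie in the ball chosen for the set. ∎

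### 3.3 SELECTING THE CANDIDATE VERTICES

A cover may leave many thin components. We select linearly many of them with a short fingerprint, as in the container method of [Kleitman and Winston, 1982].

Let $H\subseteq V$, and let $\mathcal C$ be a family of components of $G-H$. For $I\subseteq H$, let $\Gamma(I)$ be the set of members of $\mathcal C$ with a neighbor in $I$.

**Lemma 3.5** *Let $L,\Lambda$ be positive integers. From any $I\subseteq H$ we can compute in polynomial time a family $\mathcal C(I)\subseteq\mathcal C$ of size at most $(L+\Lambda)|H|$, so that the following holds. For every $A\subseteq H$ there are sets $I\subseteq A$ and $Q\subseteq H$, with $|I|\le L|H|/\Lambda$, such that:*

1. *every $C\in\Gamma(A)\setminus\mathcal C(I)$ has $N(C)\subseteq Q$;*
2. *each vertex of $Q$ can be given $L$ adjacent members of $\Gamma(A)$, with no member given twice.*

PROOF Call a subfamily of $\mathcal C$ independent if each member can be assigned to one of its neighbors so that no vertex receives more than $L$ members. This is a transversal matroid of rank at most $L|H|$.

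Given $I$, take a basis of $\Gamma(I)$. For each $h\in H$ with

$$\operatorname{rank}\Gamma(I\cup\{h\})\le\operatorname{rank}\Gamma(I)+\Lambda,\tag{3}$$

extend this basis to a basis of $\Gamma(I\cup\{h\})$. Let $\mathcal C(I)$ be the union of all these bases. It has the stated size.

Given $A$, start with $I=\emptyset$ and add to $I$ any $h\in A$ that violates (3), until there is none. Each addition raises the rank by more than $\Lambda$, so $|I|\le L|H|/\Lambda$.

The bases chosen for the vertices $h\in A$ lie in $\Gamma(A)$ and together span it. Thus $\mathcal C(I)$ contains a basis of $\Gamma(A)$. Fix an assignment for this basis, and let $Q$ be the set of vertices that receive $L$ members. The second claim follows. If some $C\in\Gamma(A)$ outside the basis had a neighbor outside $Q$, we could add $C$ to the basis. This proves the first claim. ∎

Each envelope contributes only a bounded number of candidates, even when envelopes overlap.

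**Lemma 3.6** *Let $W\cup D\subseteq H$, and let $\mathcal P$ be a family of sets $P\subseteq V\setminus(W\cup D)$ with $|N(P)\setminus D|<r$. In time polynomial in $n$ and $|\mathcal P|$, without knowing $\pi$, we can find $Z\supseteq H$ with $|Z|\le|H|+2r(t+1)^r|\mathcal P|$ and the following property. If $X$ is a $\pi$-cut with $D\subseteq X\subseteq H\cup\bigcup\mathcal P$, then $Z$ contains a $\pi$-cut of size at most $|X|$.*

PROOF Number the vertices. Order vertex sets by size, and break ties in favor of the set that contains the least vertex of the symmetric difference.

A *pattern* for $P$ is a map $\lambda:N(P)\to\{0,\dots,t\}$ that is zero on $D\cap N(P)$. There are at most $(t+1)^r$ patterns. A set $X_P\subseteq P$ *solves* $\lambda$ if no component of $G[P\setminus X_P]$ has neighbors with two different nonzero values.

Let $Z$ consist of $H$, all the sets $N(P)$, and the first solution of each pattern whenever that solution has fewer than $r$ vertices. The size bound follows.

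Solving a pattern is a vertex multiway cut problem in $G[P]$, with one added undeletable terminal for each nonzero value. Whether it has a solution of a given size below $r$ can be decided in time $4^rn^{O(1)}$ [Chen et al., 2009]. To find the first solution, scan the vertices in order. Keep a vertex if some minimum solution contains it together with those already kept.

Now let $X^*$ be the first $\pi$-cut with $D\subseteq X^*\subseteq H\cup\bigcup_PN[P]$. Then $|X^*|\le|X|$. Fix a separation with separator $X^*$ that respects $\pi$. For $P\in\mathcal P$, let $\lambda$ record the sides of the vertices of $N(P)$, with 0 standing for $X^*$. The set $X^*\cap P$ solves $\lambda$.

For any solution $X_P$ of $\lambda$, the set $(X^*\setminus P)\cup X_P$ is also a $\pi$-cut. Indeed, each component of $G[P\setminus X_P]$ avoids $W$ and can join the side of its neighbors. So $X^*\cap P$ is the first solution of $\lambda$. The set $(X^*\setminus P)\cup N(P)$ is a $\pi$-cut too, so $|X^*\cap P|\le|N(P)\setminus D|<r$. Hence $X^*\cap P\subseteq Z$ for every $P$, and $X^*\subseteq Z$. ∎

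### 3.4 THE SPARSIFICATION PROCEDURE

Put $c_1=1+3t+24r/\sigma$ and $L=\lceil4t/\delta\rceil$. Choose an integer $\Lambda\ge2L$ with $c_1h_2(L/\Lambda)\le\delta/(2t)$, where $h_2$ is the binary entropy function. Figure 1 gives the procedure.

---

PROCEDURE sparsify($G,W,t,\delta$)

1. Set every $A_i$ to $\emptyset$ and close the state.
2. If $\Phi>3tw$, return $W$. Otherwise apply Lemma 3.4. If it gives a cover $(B,\mathcal B)$, go to step 6.
3. Draw $Y$ uniformly from the packing.
4. If two indices have price at most $M$ for $Y$, make the replacement of Lemma 3.3. Otherwise choose an index $i$ as follows and apply grow$(i,Y)$. With probability $1-\sigma$, take the first index of least price. With probability $\sigma$, take a uniformly random index.
5. Close the state and go to step 2.
6. Let $H=T\cup B$, and let $\mathcal C$ be the set of components of $G[F\setminus B]$. Draw $I_1,\dots,I_t$ independently and uniformly from the subsets of $H$ of size at most $L|H|/\Lambda$.
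7. Let $\mathcal P$ contain one envelope for each member of $\mathcal B$ and one for each thin member of $\bigcup_i\mathcal C(I_i)$. Return the set $Z$ of Lemma 3.6.

---

Figure 1: Sampling a linear number of candidate cut vertices.

**Lemma 3.7** *With probability at least $2^{-\delta w/2}$, the procedure reaches step 6 in a good state.*

PROOF We claim that from a closed good state at step 2 this probability is at least $\beta^{3tw-\Phi}$. Such a state has $\Phi\le3tw$, and we use downward induction on $\Phi$. If step 2 finds a cover, the probability is 1.

Otherwise fix a witness $(S_1,\dots,S_t,X)$. Since $|X|\le2w$, the set $Y$ misses $X$ with probability at least $1-\sigma$. Fix such a $Y$. It is connected, so $Y\subseteq S_i$ for some $i$. In each of the following cases, Lemma 3.3 or Corollary 3.2 shows that the stated event leads to a closed good state, and (1) bounds the rise of $\Phi$.

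- Two prices are at most $M$. The replacement is made with probability 1, and $\Phi$ rises by at least $g=1$.
- At most one price is at most $M$, and $i$ is the first index of least price. Step 4 chooses $i$ with probability at least $1-\sigma$, and $\Phi$ rises by at least $g=1$.
- Neither case applies. Then $m_i(Y)>M$.ep 4 chooses $i$ with probability at least $\sigma/t$, and $\Phi$ rises by at least $g=M$.

In every case the event has probability at least $\beta^g/(1-\sigma)$. By induction, the probability of success given $Y$ is at least $\beta^{3tw-\Phi}/(1-\sigma)$. Averaging over $Y$ proves the claim.

The state after step 1 is closed and good, and $\beta^{3tw}\ge2^{-\delta w/2}$. ∎

**Theorem 3.8** *There is a computable function $c(t,\delta)$ such that sparsify$(G,W,t,\delta)$ runs in time $c(t,\delta)n^{O(1)}$ and returns a set $Z\supseteq W$ of size at most $c(t,\delta)|W|$. For every partition $\pi$ of $W$ into $t$ parts, with probability at least $2^{-\delta|W|}$ the set $Z$ contains a $\pi$-cut of size at most $\mu(\pi)+\delta|W|$.*

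PROOF Every pass through step 4 puts $Y$ into a region, so by (1) there are at most $3tw+1$ passes. At step 6 we have $|H|\le c_1w$, and at step 7 we have $|\mathcal P|\le(1+t(L+\Lambda))c_1w$. The bounds on time and size follow from Lemmas 3.4–3.6.

Suppose step 6 is reached in a good state, with witness $(S_1,\dots,S_t,X)$. The members of $\mathcal C$ are components of $G-H$. Since $X$ avoids the regions, $X\subseteq H\cup\bigcup\mathcal C$.

For each $i$, apply Lemma 3.5 with $A=H\cap S_i$ to obtain sets $I_i^*$ and $Q_i$. Each $I_i$ is drawn from at most $2^{h_2(L/\Lambda)|H|}\le2^{\delta w/(2t)}$ possibilities. So with probability at least $2^{-\delta w/2}$ we have $I_i=I_i^*$ for all $i$. Assume this happens. Together with Lemma 3.7, this accounts for the stated probability.

A member of $\mathcal C$ that has neighbors in both $S_i$ and $S_j$, where $j\ne i$, must meet $X$. By Lemma 3.5, each vertex of $Q_i\cap\bigcup_{j\ne i}S_j$ has $L$ such members of its own. Hence the set

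$$J=\bigcup_i\Big(Q_i\cap\bigcup_{j\ne i}S_j\Big)$$

has at most $t|X|/L\le\delta w/2$ vertices. Move them into the separator.

Now let $C\in\mathcal C$ lie outside every $\mathcal C(I_i)$. If $C$ has a neighbor in $S_i$, then $N(C)\subseteq Q_i$, and so $N(C)\subseteq S_i\cup X\cup J$. We can then move all of $C$ to side $i$, including its separator vertices. If $N(C)\subseteq X$, we move $C$ to side 1. These moves respect $\pi$, because $C$ avoids $W$.

After doing this for every such $C$, we have a $\pi$-cut $X'\supseteq D$ with

$$|X'|\le|X|+|J|\le\mu(\pi)+\delta w.$$

Each vertex of $X'\setminus H$ lies in a member of some $\mathcal C(I_i)$, and that member is thin or lies in $\bigcup\mathcal B$. Thus $X'\subseteq H\cup\bigcup\mathcal P$, and Lemma 3.6 completes the proof. ∎

## 4 USING SPARSIFIED 3-WAY SEPARATORS

Fix a rational $\epsilon\in(0,1]$. Given $k$, a *split* of $W$ is a 3-way separation with

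$$|X|\le(1+\epsilon/2)k\quad\text{and}\quad|W\cap S_i|\le|W|/2\ \text{ for }i=1,2,3.$$

Let $b=\lfloor(2+\epsilon)k\rfloor$. Both algorithms split sets $W$ of size $b+1\le4k$. For these sets $|X|<|W|/2$, and so

$$|X\cup(W\cap S_i)|\le b.\tag{4}$$

### 4.1 FINDING A SPLIT

The following is the only result about satisfiability that we use.

**Theorem 4.1 ([Claude, 2026, OpenAI, 2026])** *Satisfiability of a 3-CNF formula with $N$ variables and length $\ell$ can be decided in time $2^{o(N)}\ell^{O(1)}$.*

A satisfying assignment can be found within the same bound by fixing variables one at a time. A bounded-error algorithm would serve equally well, after amplification.

**Lemma 4.2** *There is a randomized algorithm that, given $G$, $k$, a nonempty set $W$ with $|W|\le4k$, and an integer $s\ge1$, returns a split of $W$ or "failure" in time $2^{o(k)}s\,n^{O(1)}$. If $W$ has a balanced partition $\pi$ with $\mu(\pi)\le k$, then the probability of failure is at most $2^{-s}$.*

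PROOF First fix $\delta\le\epsilon/8$. One trial computes $Z=\text{sparsify}(G,W,3,\delta)$ and searches for a split of $W$ in the torso on $Z$. Such a split extends to $G$.

The search is a satisfiability problem. Each vertex of $Z$ has four variables, exactly one of which is true, to indicate its part. Clauses of length two forbid torso edges between different sides. Each of the four cardinality conditions is checked by a binary tree of adders with $O(|Z|)$ gates. With one variable per gate, we obtain a 3-CNF formula with $O(|Z|)$ variables and $O(|Z|^2)$ clauses. Since $|Z|\le4c(3,\delta)k$, Theorem 4.1 solves it in time $2^{o(k)}$.

Suppose the partition $\pi$ exists. By Theorem 3.8, with probability at least $2^{-4\delta k}$ the set $Z$ contains a $\pi$-cut of size at most $k+4\delta k\le(1+\epsilon/2)k$. The trial then succeeds. So $(s+k)2^{\lceil4\delta k\rceil}$ trials all fail with probability at most $e^{-s-k}$. Once $k$ is large enough in terms of $\delta$, they take time $2^{5\delta k}s\,n^{O(1)}$.

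To obtain a single algorithm, interleave these computations for $\delta=\epsilon/(8j)$, $j=1,\dots,k$, and return the answer of the first to halt. The failure probability is at most $ke^{-s-k}\le2^{-s}$. For every fixed $j$ and all large $k$, the time is at most $k2^{k/j}s\,n^{O(1)}$, with an exponent of $n$ that does not depend on $j$. This is the claimed bound. ∎

### 4.2 FACTOR-$(2+\epsilon)$ APPROXIMATION ALGORITHM

The procedure in Figure 2 uses Lemma 4.2 inside the local improvement scheme of [Korhonen, 2021].

---

PROCEDURE split-triang($G,k$)

1. Start with the empty graph $G'$ and one empty bag.
2. For each vertex $v$ of $G$ in turn, add $v$ to the induced subgraph $G'$ and to every bag. Then, while some bag $W$ has $b+1$ vertices:

   (a) Find a split $(S_1,S_2,S_3,X)$ of $W$ in $G'$ by Lemma 4.2, with $s=3n$. On failure, report that the treewidth exceeds $k-1$ and stop.

   (b) Apply Lemma 2.4 with $Z=W\cup X$. Use the star whose central bag is $X$ and whose three leaf bags are $X\cup(W\cap S_i)$.

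   (c) While some bag is contained in an adjacent bag, merge the two.
3. Return the tree decomposition.

---

Figure 2: Triangulating within a factor of $2+\epsilon$.

**Theorem 4.3** *For every fixed $\epsilon$, split-triang$(G,k)$ runs in time $2^{o(k)}n^{O(1)}$. It either finds a triangulation of clique number at most $(2+\epsilon)k$ or reports that the treewidth exceeds $k-1$. If the treewidth is at most $k-1$, it finds a triangulation with probability at least $1-2^{-n}$.*

PROOF The split restricts to a separation of the torso on $W\cup X$. So the star in step (b) is a tree decomposition of this torso. By (4), its bags are smaller than $W$. Lemma 2.4 therefore applies and reduces the number of bags of size $b+1$.

Step (c) does not increase that number and leaves at most $n$ bags. Each insertion thus requires at most $n$ splits, after which every bag has at most $b$ vertices. In total there are at most $n^2$ calls to Lemma 4.2, which gives the time bound.

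If $G$ has treewidth at most $k-1$, then so does $G'$. By Lemma 2.3 and the remark after it, each call fails with probability at most $2^{-3n}$. The total failure probability is at most $n^22^{-3n}\le2^{-n}$. ∎

### 4.3 FACTOR-$(3+\epsilon)$ APPROXIMATION ALGORITHM

With a larger factor we can make the dependence on $n$ nearly linear. We may assume that $k\le n$ and $|E|\le kn$, since a denser graph has treewidth greater than $k-1$. We use two more known results.

**Theorem 4.4 ([Fomin et al., 2018])** *In time $O(k^7n\lg n)$ we can find a tree decomposition of width $O(k^2)$ or correctly conclude that the treewidth exceeds $k-1$.*

**Theorem 4.5 ([Kratsch and Wahlström, 2020])** *Given an $n$-vertex graph and a set $K$ of terminals, a randomized polynomial-time algorithm finds a set of $O(|K|^4)$ vertices with the following property. Except with probability $O(2^{-n})$, it contains a minimum $\pi$-cut for every partition $\pi$ of $K$ into three parts.*

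**Lemma 4.6** *Given also a tree decomposition of width $O(k^2)$ with $O(n)$ bags, the task of Lemma 4.2 can be carried out in time $2^{o(k)}n(s+\lg n)^{O(1)}$.*

PROOF Make the decomposition rooted and binary, and add $W$ to every bag. For a node $u$, let $K_u$ be its bag. Let $G_u$ be the subgraph induced by the bags in its subtree.

Working upward, we compute a set $Z_u\supseteq K_u$ of $O(k^8)$ vertices of $G_u$, together with the torso of $G_u$ on $Z_u$. We maintain this property:

> Every 3-way separation of $G_u$ can be replaced by one whose separator is no larger and lies in $Z_u$, and in which each vertex of $K_u$ either keeps its part or moves into the separator.

Let $Z'$ be the union of $K_u$ and the sets computed for the children of $u$. The torso $G^*$ of $G_u$ on $Z'$ is the union of $G[K_u]$ and the children's torsos. Attach two pendant terminals to each vertex of $K_u$ in $G^*$, and apply Theorem 4.5. Let $Z_u$ consist of $K_u$ and the returned vertices of $Z'$.

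To check the property, take a separation of $G_u$ and make the replacement in each child's graph in turn. Each replacement is valid in $G_u$, since a child's graph attaches to the rest only through the child's bag. The two children's graphs overlap only in $K_u$, so the resulting separator $X$ lies in $Z'$.

Now partition the pendant terminals. Both terminals at a vertex of $S_i$ go to part $i$, and the two terminals at a vertex of $X$ go to different parts. Then $X$ is a cut for this partition. Take a minimum cut in the returned set, and replace any pendant terminal in it by its neighbor. The result is a cut inside $Z_u$ of size at most $|X|$. It contains $X\cap K_u$, and each vertex of $K_u$ outside it keeps its side. Extending the separation from $G^*$ to $G_u$ proves the property.

At the root we obtain a torso of $G$ with $O(k^8)$ vertices that preserves $\mu(\pi)$ for every partition $\pi$ of $W$ into three parts. Apply Lemma 4.2 to it with parameter $s+1$, and extend the split to $G$. There are $O(n)$ uses of Theorem 4.5. Padding each input with $O(s+\lg n)$ isolated vertices makes their total failure probability at most $2^{-s-1}$. ∎

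Figure 3 gives the recursion. It follows the one in [Amir, 2001], and controls the depth through the choice of padding vertices, as in [Bodlaender et al., 2016].

---

PROCEDURE fast-triang($C,K$)

Here $G[C]$ is connected, $|N(C)|\le b$ and $K\subseteq C$. Initially, call it with $(C,\emptyset)$ for each component $C$ of $G$.

1. If $|N[C]|\le b+1$, return the single bag $N[C]$.
2. Apply Theorem 4.4 to $G[N[C]]$. If $K=\emptyset$, choose a bag whose removal leaves at most $|C|/2$ vertices of $C$ in each component, and let $K$ be its intersection with $C$.
3. Enlarge $N(C)$ to a set $W\subseteq N[C]$ of size $b+1$ that meets $K$.
4. Find a split of $W$ in $G[N[C]]$ by Lemma 4.6, with $s=\lceil2\lg n\rceil$. Let $X$ be its separator.
5. Create the root bag $W\cup X$. For each component $C'$ of $G[C\setminus(W\cup X)]$, attach the result of fast-triang($C',K\cap C'$) below it.

If step 2 or step 4 fails, report that the treewidth exceeds $k-1$ and stop.

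---

Figure 3: Triangulating in time nearly linear in $n$.

**Theorem 4.7** *For every fixed $\epsilon>0$, a randomized algorithm running in time $2^{o(k)}n\lg^{O(1)}n$ either finds a triangulation of clique number at most $(3+\epsilon)k+1$ or reports that the treewidth exceeds $k-1$. If the treewidth is at most $k-1$, it finds a triangulation with probability at least $1-1/n$.*

PROOF Each component $C'$ in step 5 lies in one side $S_i$, and $N(C')\subseteq X\cup(W\cap S_i)$. By (4), the recursive call satisfies $|N(C')|\le b$. Its root bag contains $N(C')$. By induction, each call returns a tree decomposition of $G[N[C]]$ whose bags have at most $b+1+(1+\epsilon/2)k\le(3+3\epsilon/2)k+1$ vertices. Running the procedure with $2\epsilon/3$ in place of $\epsilon$ gives the stated clique number.

The bag in step 2 is a weighted centroid of the decomposition. It meets $C$, because $G[C]$ is connected. Along any branch of the recursion, $K$ loses a vertex in each call. It is therefore empty after $O(k^2)$ calls, and by then $|C|$ has at least halved. So the depth is $O(k^2\lg n)$.

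The sets $C$ at one depth are disjoint, so their sets $N[C]$ have total size $O(kn)$. Theorem 4.4 and Lemma 4.6 now give the time bound.

Each call has a vertex of $C$ that it passes to no child's component, so there are at most $n$ calls. If the treewidth is at most $k-1$, each fails with probability at most $n^{-2}$. ∎

## 5 CONCLUSIONS

We showed that multiway vertex cuts among $k$ terminals can be sparsified to $O_\delta(k)$ candidate vertices, at the cost of $\delta k$ extra cut vertices and $2^{\delta k}$ repetitions. Together with subexponential 3-SAT, this approximates treewidth within $2+\epsilon$ in time $2^{o(k)}n^{O(1)}$, and within $3+\epsilon$ with nearly linear dependence on $n$. A constant factor thus needs less than exponential time in $k$, although it needs more than polynomial time unless $\mathrm P=\mathrm{NP}$.

The constants in our reduction are very large, and we make no practical claim for the algorithms. We do not know whether the random choice from the packing can be avoided. We also leave open whether a factor below 2 is possible in time $2^{o(k)}n^{O(1)}$.
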